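# The open ASEP mixes in time $N^{3/2}$, without cutoff, in the whole maximal current phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Gantert, Nestoridi and Schmid that the open asymmetric simple exclusion process in the maximal current phase has mixing time of order $N^{3/2}$ and no cutoff. We trap all trajectories inside a stationary system with conserved second class particles. The positions of these particles are governed by the chain of Askey–Wilson weights of Gasper and Rahman.

## 1. Introduction

In the open ASEP on sites $1,\dots,N$, particles jump right at rate $1$ and left at rate $q\in[0,1)$, subject to exclusion. They enter and leave site $1$ at rates $\alpha$ and $\gamma$, and leave and enter site $N$ at rates $\beta$ and $\delta$. Put $v=(1-q)/2$. The *maximal current phase*, including its boundary, is
$$\alpha-\gamma\ge v,\qquad \beta-\delta\ge v,\qquad \gamma,\delta\ge0. \tag{MC}$$
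The case $\alpha-\gamma=\beta-\delta=v$ is the *triple point*. Let $d_N(t)$ be the worst-case total variation distance from stationarity, and let $t_{\rm mix}(\varepsilon)=\inf\{t:d_N(t)<\varepsilon\}$.

Gantert, Nestoridi and Schmid [GNS, Conjecture 1.9] conjectured that under (MC), $t_{\rm mix}(\varepsilon)$ has order $N^{3/2}$ for every $\varepsilon$ and that there is no cutoff.

**Previous results.**

- At the triple point, [GNS] proved the bound $O(N^3)$.
- For the totally asymmetric case $q=\gamma=\delta=0$, Schmid [S] obtained the order $N^{3/2}$ up to a logarithm, and Schmid and Sly [SS] removed the logarithm. Both use last passage percolation, which is unavailable for $q>0$.
- For $q>0$, Ferrari and Schmid [FS] obtained the order $N^{3/2}$ at the triple point. They also treat weak asymmetry, which we do not.

To my knowledge, for $q>0$ the order was unknown everywhere else in the phase, and absence of cutoff was open.

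**Theorem.** *Fix $q\in[0,1)$ and rates satisfying (MC).*

*(a) For every $s>0$ there is $p>0$ such that, for all large $N$, with probability at least $p$ all initial configurations have coalesced under the basic coupling by time $sN^{3/2}$.*

*(b) $\lim_{s\downarrow0}\liminf_{N\to\infty}d_N(sN^{3/2})=1$.*

*Consequently $t_{\rm mix}(\varepsilon)\asymp N^{3/2}$ for every $\varepsilon\in(0,1)$, and there is no cutoff. Moreover, every nonzero eigenvalue of the generator has real part at most $-cN^{-3/2}$.*

**Method.** Gasper and Rahman [GR] build a multivariable weight by letting two parameters of each Askey–Wilson weight depend on the next variable. When all their link parameters equal $q$, the moments of this weight give the joint law of the spacings between conserved second class particles. The weight is positive, and the reservoirs enter only through its two end factors. This lets us discard the boundary parameters and show that a macroscopic central window is usually free of such particles (Lemma 3).

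We then show that all trajectories soon agree on this window. Finally, a local slowdown, which has positive probability, spreads the agreement to the whole system.

Besides textbook facts, we use classical $q$-Hermite identities and one theorem of Tracy and Widom, stated in Section 5. Constants $c,C>0$ depend only on the rates unless indicated. Intervals of positions consist of integers.

## 2. Height functions

A *height function* is a real function with increments $\pm1$ on an interval of *vertices*. A height function $h$ on $[0,N]$ encodes the configuration in which site $x$ is occupied exactly when $h(x)=h(x-1)-1$. Write $\operatorname{osc}h=\max h-\min h$.

Each vertex $x$ has two independent Poisson clocks, which act by
$$\text{up: } h(x)\leftarrow\min_{y\sim x}h(y)+1,\qquad \text{down: } h(x)\leftarrow\max_{y\sim x}h(y)-1. \tag{1}$$
The up and down rates are $(1,q)$ at interior vertices, $(\alpha,\gamma)$ at $0$, and $(\beta,\delta)$ at $N$. The resulting *solutions* encode the open ASEP. Using the same clocks for all of them is the basic coupling.

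The updates commute with adding constants. They preserve both the order of heights and the sitewise order of configurations. Deleting up-rings lowers a solution.

A *bulk path* is an adapted process of height functions on $[0,N]$ that follows (1) at the interior vertices. The *free process* on an interval $I$ follows (1) using only neighbours in $I$. At the two ends of $I$ it uses rate-one up-clocks and no down-clocks. It is therefore an open ASEP with $\alpha=\beta=1$, $\gamma=\delta=0$, and its dynamics is invariant under reflection of $I$.

If $I\subset[1,N-1]$, a bulk path that starts below a free process on $I$ stays below it. So does a free process on an interval containing $I$.

We call a height process stationary if its configuration is stationary. Auxiliary stationary initial states are always sampled independently of everything else.

**Lemma 1.** *Let $h,g$ be bulk paths with configurations $\eta,\xi$. Call a site $x$ bad if $\eta(x)>\xi(x)$. Suppose that after any change at an end vertex, the adjacent site is not bad. If*
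$$\min(h_t-g_t)>\max(h_0-g_0),$$
*then no site is bad at time $t$. The same holds if "bad" means $\eta(x)<\xi(x)$.*

*Proof.* Bad sites are the downward steps of $f=h-g$, whose steps lie in $\{0,\pm2\}$. After a ring at an interior vertex $x$, the value $f(x)$ lies between $f(x-1)$ and $f(x+1)$. So if $f$ has a step from level $j+2$ to level $j$ after the ring, it had one before. Changes at the ends create no downward steps. Hence every downward step stays at levels at most $\max f_0$. Upward steps are treated in the same way. ∎

The next lemma adapts the label coupling of Balázs and Seppäläinen [BS]; see also [ACH]. Let $\mathfrak p(i)$ be the number of partitions of $i$, and put $\epsilon_j=\sum_{i\ge j}\mathfrak p(i)q^i$. Then $\epsilon_j\to0$.

**Lemma 2.** *Let $h,g$ be solutions such that $(h_0-g_0)/2$ is integer-valued and nondecreasing. Let $k$ be the solution started from $\min(h_0,g_0)$. Fix $t\ge0$ and an integer $j\ge1$. With probability at least $1-\epsilon_j$,*
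$$k_t(x)=\min(h_t(x),g_t(x))\quad\text{at every $x$ with } |h_t(x)-g_t(x)|\ge2j .$$

*Proof.* Put $u=(h-g)/2$. We may assume $u_0(0)<0<u_0(N)$, since otherwise $k=h$ or $k=g$. The configuration of $k$ always lies between those of $h$ and $g$. Give the label $i$ to the discrepancy between $h$ and $g$ at which $u$ steps from $i-1$ to $i$.

Let $\omega_t(i)$ be the occupation of that site in $k$, frozen once the discrepancy leaves the system. Initially $\omega_0(i)=1_{i\ge1}$. Each update preserves the identity
$$\tfrac12(k_t(x)-g_t(x))=u_0(0)+\#\{i\le u_t(x):\omega_t(i)=0\}. \tag{2}$$

The word $\omega$ changes only at rings between two adjacent discrepancies, and such rings do not affect $(h,g)$. Given the trajectory of $(h,g)$, it is therefore an ASEP on a closed segment whose edges are active at prescribed times.

Let $\operatorname{inv}\omega$ count the pairs consisting of a particle and a hole to its right. The law proportional to $q^{\operatorname{inv}}$ is reversible for every edge, and $\omega_0$ is extremal in the height order. Comparison with a copy started from this law gives $\mathbb P(\operatorname{inv}\omega_t\ge j)\le\epsilon_j$, because at most $\mathfrak p(i)$ words have $i$ inversions.

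If $\operatorname{inv}\omega_t<j$, all holes have labels below $j$ and all particles have labels above $-j$. Now apply (2). ∎

## 3. Stationary estimates from the Gasper–Rahman weight

### 3.1 Light particles and the chain integral

The *light process* $\zeta$ has site values $0<*<1$, where $*$ is called a light particle. An interior up-ring sorts the two adjacent sites increasingly, and a down-ring sorts them decreasingly. Boundary rings act on $0$ and $1$ as before and leave $*$ unchanged. The number $r$ of light particles is conserved. See [U, SY] for this model.

We recall its matrix product solution [DEHP, USW, U]. Put $\varpi(n)=1/(q;q)_n$, which is bounded above and below, and $\langle f,g\rangle=\sum_{n\ge0}\varpi(n)f(n)g(n)$. Define
$$Df(n)=f(n)+f(n+1),\qquad Ef(n)=f(n)+(1-q^n)f(n-1),\qquad Af(n)=q^nf(n),$$
and $Q=D+E$. Here $0^0=1$. The operators $D$ and $E$ are adjoint, and
$$DE-qED=(1-q)Q,\qquad DA-qAD=AE-qEA=(1-q)A .$$

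Let $a\ge a'$ be the roots of $\alpha z^2-(1-q-\alpha+\gamma)z-\gamma$, and define $b\ge b'$ from $\beta,\delta$ in the same way. Under (MC), $a,b\in[0,1]$ and $a',b'\in(-1,0]$. Put
$$W_{a,a'}(n)=\sum_{j=0}^n\binom nj_q a^j(a')^{n-j}.$$
This bounded sequence satisfies $W(n+1)=(a+a')W(n)-aa'(1-q^n)W(n-1)$. Hence
$$(\alpha D-\gamma E)W_{a,a'}=(1-q)W_{a,a'},\qquad(\beta D-\delta E)W_{b,b'}=(1-q)W_{b,b'}.$$

With $\mathsf X_1=D$, $\mathsf X_0=E$, $\mathsf X_*=A$, the weight
$$\Omega(\zeta)=\langle W_{a,a'},\mathsf X_{\zeta(1)}\cdots \mathsf X_{\zeta(N)}W_{b,b'}\rangle$$
converges absolutely when $r\ge1$, and it is stationary. To check this, let $\chi_x=1,0,-1$ according as $\zeta(x)=1,*,0$, and let $\Omega_x$ be the weight with site $x$ deleted. By the relations above, the net flow into $\zeta$ from the bond $(x,x+1)$ is $(1-q)(\chi_{x+1}\Omega_{x+1}-\chi_x\Omega_x)$. The ends contribute $(1-q)\chi_1\Omega_1$ and $-(1-q)\chi_N\Omega_N$. The sum is zero.

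For $z=e^{i\varphi}$, $0\le\varphi\le\pi$, put
$$\nu(d\varphi)=(q,z^2,z^{-2};q)_\infty\frac{d\varphi}{2\pi},\qquad G_{a,a'}(\varphi)=\frac{(aa';q)_\infty}{(az,a/z,a'z,a'/z;q)_\infty}.$$
We use the orthogonality relation, the recurrence and the $q$-Mehler formula for the continuous $q$-Hermite polynomials $H_n$ [I, §13.1]. They say that $f\mapsto\sum_n\varpi(n)f(n)H_n(\cos\varphi|q)$ is an isometry from $\ell^2(\varpi)$ onto $L^2(\nu)$ under which:

- $Q$ becomes multiplication by $2+2\cos\varphi$;
- $W_{a,a'}$ becomes $G_{a,a'}$, for $|a|,|a'|<1$;
- $A$ becomes the integral operator with kernel $G_{qz',q/z'}(\varphi)$.

Therefore
$$
\begin{aligned}
&\langle W_{a,a'},Q^{m_0}AQ^{m_1}\cdots AQ^{m_r}W_{b,b'}\rangle\\
&\quad=\int G_{a,a'}(\varphi_0)\prod_{j=1}^rG_{qz_j,q/z_j}(\varphi_{j-1})\;G_{b,b'}(\varphi_r)\prod_{j=0}^r(2+2\cos\varphi_j)^{m_j}\,\nu(d\varphi_j).
\end{aligned}\tag{3}
$$
The left side is the total $\Omega$-weight of configurations whose light particles have spacings $m_0,\dots,m_r$. Up to a constant, the right side is a moment of the weight [GR, (2.3)] with $r+1$ variables and all link parameters equal to $q$. (Askey–Wilson chains also describe the single-species stationary law [BW].)

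The density of $G_{a,a'}\,d\nu$ stays bounded as $a\uparrow1$. So for $r\ge1$, (3) extends to $a=1$ and to $b=1$ by dominated convergence.

For fixed $r$, every state leads to $0\cdots0*\cdots*$, so the stationary law is unique. Since (3) is positive, $\Omega$ is a positive multiple of that law for each $r\ge1$.

**Lemma 3 (an empty window).** *Given $K,\varepsilon>0$, there is $w\in(0,1/100)$ with the following property. For large $N$, the light process has a stationary law with $r\ge K\sqrt N$ almost surely, under which the window $|x-N/2|\le4wN$ contains no light particle with probability at least $1-\varepsilon$.*

*Proof.* Normalize $\Omega$ on $\{r\ge K\sqrt N\}$. Put $\bar a=\lfloor a\rfloor$ and $\bar b=\lfloor b\rfloor$, both in $\{0,1\}$. The ratios $G_{a,a'}/G_{\bar a,0}$ and $G_{b,b'}/G_{\bar b,0}$ lie between positive constants, and all factors in (3) are nonnegative. So replacing the boundary vectors by $\bar a^n$ and $\bar b^n$ changes the weight of any set of light positions by a bounded factor, uniformly in $N$ and $r$. We make this replacement.

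Now $P=(Q+A)/4$ is the kernel of a lazy birth-and-death chain $(n_k)$. Mark the steps that use $A$, and let $R_k$ count the marks up to time $k$. The marked chain is reversible for $\varpi$. Also $S_k=n_k-n_0-R_k$ is a random walk with steps $-1,0,1$ of probabilities $\frac14,\frac12,\frac14$.

After division by $4^N$, the weight of an event $\mathcal A$ concerning the light positions is
$$\mathcal W(\mathcal A)=\sum_i\varpi(i)\,\bar a^{\,i}\,\mathbb E_i\big[\bar b^{\,n_N};\ \text{the marked steps satisfy }\mathcal A\big].$$

The drift of $n_k^2$ is bounded above, so $\mathbb E_0n_k^2\le Ck$. Hence
$$\sum_{j<k}P^j(0,0)\le4\,\mathbb E_0R_k=4\,\mathbb E_0n_k\le C\sqrt k .$$
By laziness and reversibility, $P^j(0,0)$ is nonincreasing in $j$. The chain is also stochastically monotone. Therefore
$$P^k(0,i)/\varpi(i)=P^k(i,0)\le P^k(0,0)\le C/\sqrt k. \tag{4}$$

Let $m$ be the number of sites in the window. Since $n_k\ge n_0+S_k$,
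$$\sum_i\mathbb P_i(R_m\ge1)\le\sum_i\Big(\mathbb P\big(\min_{k\le m}S_k\le-i/2\big)+\min(1,mq^{i/2})\Big)\le C\sqrt m .$$
At least $N/3$ sites lie on each side of the window. We use (4) at an end whose parameter is $0$, and invariance of $\varpi$ or $P1=1$ at an end whose parameter is $1$. This gives
$$\mathcal W(\text{a light particle in the window})\le CN^{(\bar a+\bar b-2)/2}\sqrt m. \tag{5}$$

We claim that
$$\mathcal W(r\ge K\sqrt N)\ge c_KN^{(\bar a+\bar b-1)/2}. \tag{6}$$
We have $R_k\ge-n_0-S_k$. By the central limit theorem, $\mathbb P_i(R_k\ge K\sqrt N)\ge c_K$ for $i\le\sqrt N$ and $N/3\le k\le N$. This proves (6) when $\bar b=1$. The case $(\bar a,\bar b)=(1,0)$ follows by time reversal.

For $(\bar a,\bar b)=(0,0)$, put $k=\lfloor N/2\rfloor$ and $f(i)=\mathbb P_0(R_k\ge K\sqrt N,\ n_k=i)$. The bound on $\mathbb E_0n_k^2$ gives $\sum_{i\le C_K\sqrt N}f(i)\ge c_K/2$. By reversibility, with one holding step if $N$ is odd, the left side of (6) is at least $\frac12\sum_if(i)^2/\varpi(i)$. Cauchy–Schwarz now gives (6).

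The ratio of (5) to (6) is at most $C_K\sqrt w$. Choose $w$ small. ∎

### 3.2 Comparison processes

Fix $\theta_0\in(0,1]$ with $qe^{4\theta_0}<1$. For $0\le\theta\le\theta_0$, the *$\theta$-process* is the free process on $[0,N]$ with its up-clock at $N$ thinned to rate $(1-q)/(1+e^\theta)$. Put $v_\theta=v/\cosh^2(\theta/2)$.

**Lemma 4.** *Let $X$ be a stationary $\theta$-process, or let $\theta=0$ and let $X$ be a stationary free process. Put $\lambda=\theta+N^{-1/2}$. For large $N$, uniformly in $\theta$ and $t$,*
$$\mathbb E\,e^{\lambda\operatorname{osc}X_0}\le Ce^{C\lambda^2N},\qquad \mathbb E\operatorname{osc}X_0\le C\lambda N, \tag{7}$$
$$\mathbb E\,|X_t(0)-X_0(0)-v_\theta t|\le C\lambda\,(N+t/\sqrt N). \tag{8}$$

*Proof.* Use the matrix product weights with $r=0$ and boundary vectors $(-q)^n$ and $b^n$. Here $b=e^\theta$ for the $\theta$-process and $b=-q$ for the free process. All sums converge because $q|b|<1$. Let $Z_N(b)$ be the total weight. The left boundary relation shows that the stationary current $J_N(b)$ satisfies
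$$J_N(b)Z_N(b)=(1-q)Z_{N-1}(b),\qquad Z_0(b)=1/(-qb;q)_\infty .$$
In particular $Z_N(b)>0$.

*Mean growth.* For $-1<b\le1$, formula (3) gives
$$Z_N(b)=\int(2+2\cos\varphi)^NG_{-q,0}G_{b,0}\,d\nu .$$
The density of $G_{-q,0}G_{b,0}\,d\nu$ is comparable to $\sin^2\varphi$ when $|b|\le qe^{\theta_0}$, and to $\cos^2(\varphi/2)$ when $b=1$. Hence, for $|b|\le qe^{\theta_0}$,
$$Z_N(b)\asymp4^NN^{-3/2},\qquad 4Z_{N-1}(b)-Z_N(b)\le C4^NN^{-5/2},$$
while $Z_N(1)\asymp4^NN^{-1/2}$. In particular $2J_N(-q)\le v+C/N$.

Thinning up-clocks lowers the current in every system size. So for $b=e^\theta$,
$$Z_N(b)\ge cZ_N(1)\ge c4^NN^{-1/2}.$$
Applying $Q$ to $b^n$ gives
$$Z_N(b)=(2+b+b^{-1})Z_{N-1}(b)-b^{-1}Z_{N-1}(qb).$$
It follows that $2J_N(b)\le v_\theta+C/N$. In both cases,
$$\mathbb E[X_t(0)-X_0(0)]\le v_\theta t+Ct/N. \tag{9}$$

*Oscillation.* Let $b=e^\theta$. Expand each $D$ and $E$ into its two terms and bound $1-q^n$ by $1$. The index $n$ then follows a path $i+S\ge0$, with $S$ the lazy walk above. Up steps are particles, down steps are holes, and each flat step is either with equal weight. Thus, given $S$, the height plus $S$ is a simple random walk with at most $N$ steps. Using the lower bound on $Z_N(b)$,
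$$\mathbb E\,e^{\lambda\operatorname{osc}X_0}\le C\sqrt N\,e^{C\lambda^2N}\sum_iq^i\,\mathbb E\big[e^{2\lambda(i+\max S)};\ i+S\ge0\text{ on }[0,N]\big].$$

The probability that $i+S\ge0$ on $[0,N]$ is at most $C(i+1)/\sqrt N$. So is the probability that $S$ hits $\lceil\sqrt N\rceil$ before $-i-1$. Split according to whether $\max S<\lceil\sqrt N\rceil$, and otherwise use the strong Markov property and Doob's inequality. The expectation in the sum is then at most
$$C(i+1)N^{-1/2}e^{2\lambda i+C\lambda^2N}.$$
Since $\lambda\le2\theta_0$, the sum over $i$ converges. This gives the first bound in (7), and Jensen's inequality gives the second.

The stationary free configuration is dominated by that of the $0$-process. This bounds $\max_{x<y}(X_0(x)-X_0(y))$. Reflection bounds the opposite differences, so (7) holds for the free process too.

*Lower tail.* We use an exponential identity in the spirit of [EJS]. Put $a=e^{-\lambda}$ and $b=e^\theta$. Let $Y$ have no boundary down-clocks, and boundary up-clocks thinned to the rates $\alpha'=(1-q)/(1+a)$ and $\beta'=(1-q)/(1+b)$. Start it from the Bernoulli measure of density $b/(1+b)$.

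In the generator of $Y$, multiply the off-diagonal terms for particle entry by $ab$. Apply the adjoint to the Bernoulli measure and divide by that measure. The left end, the bulk and the right end contribute
$$-\alpha'+(1-q)\eta(1),\qquad(1-q)(\eta(N)-\eta(1)),\qquad\beta'b-(1-q)\eta(N).$$
Their sum is the constant $\beta'b-\alpha'=-\frac12\int_\theta^\lambda v_u\,du\le-v_\lambda/(2\sqrt N)$. Hence
$$\mathbb E\exp\Big(-\frac{Y_t(0)-Y_0(0)-v_\lambda t}{2\sqrt N}\Big)\le1 .$$

By comparison,
$$X_t(0)-X_0(0)\ge Y_t(0)-Y_0(0)-\operatorname{osc}X_0-\operatorname{osc}Y_0 .$$
Also $v_\theta-v_\lambda\le C\lambda/\sqrt N$ and $\mathbb E\operatorname{osc}Y_0\le C\lambda N$. This bounds the mean of the negative part of the variable in (8). Together with (9), it proves (8). ∎

## 4. Growth estimates

We first need a duality for the free process on $[0,\ell]$. Its form is suggested by the transfer matrices of Lazarescu [L]. Suppose $m=(h+g)/2$ is integer-valued. Put $F(h,g)=0$ if $\min m<0$, and otherwise
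$$F(h,g)=(q^{m(\ell)+1};q)_\infty\prod_{x:\,m(x)=m(x-1)+1}(1-q^{m(x)}).$$
For $\ell\ge2$,
$$\tfrac12\,1\{\min(h+g)\ge C\log\ell\}\le F(h,g)\le1\{\min(h+g)\ge0\}. \tag{10}$$

**Lemma 5.** *For free processes, $\mathbb EF(h_t,g_0)=\mathbb EF(h_0,g_t)$.*

*Proof.* It suffices to show that, at each vertex $x$, the generator acts on $F$ in the same way through $h$ as through $g$.

Let $x$ be an end vertex, and let $j$ be the value of $m$ at its neighbour. After an up-ring for either function, $m(x)\in\{j,j+1\}$. These two values give the same $F$.

Let $x$ be interior, and put $j=m(x-1)$. We may assume $j\ge0$. If neither function has a corner at $x$, nothing changes. If exactly one does, its flip exchanges a flat and a non-flat step of $m$, which preserves $F$. If both have corners of the same type, the two actions coincide.

Finally, suppose the corners are opposite. Flipping the minimum contributes $((1-q^{j+1})-1)F$. Flipping the maximum contributes $q((1-q^j)-1)F$. These are equal. ∎

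**Lemma 6 (growth at one vertex).** *Let $T\ge1$, and let $x$ be an end of an interval $I$ of length at least $3T^{2/3}$. There is a variable $\Xi\ge0$, determined by the clocks in $I\times[0,T]$, with $\mathbb P(\Xi>u)\le Cu^{-4}$, such that every free process $h$ on $I$ satisfies*
$$h_t(x)\le h_0(x)+vt+\Xi\,T^{1/3}\qquad(0\le t\le T).$$
*If $I\subset[1,N-1]$, so does every bulk path.*

*Proof.* Let $\Gamma(t_1,t_2)$ be the height at $x$ at time $t_2$ of the free process on $I$ started at time $t_1$ from $|\cdot-x|$. It bounds the increment at $x$ of every process in the statement. It is subadditive, and nondecreasing in $t_2$. We first show that
$$\mathbb P\big(\Gamma(0,t)>vt+ut^{1/3}\big)\le Cu^{-4}\qquad(1\le t\le2T). \tag{11}$$

By comparison and reflection, we may replace $I$ by $[0,\ell]$, where $\ell=\lceil t^{2/3}\rceil$, and take $x=0$. For bounded $\ell$, (11) follows by counting rings. So let $\ell$ be large. In this proof, call a variable *small* if it exceeds $u\sqrt\ell$ with probability at most $Cu^{-4}$ for every $u>0$. By (7), the oscillation of a stationary free process on $[0,\ell]$ is small.

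Let $X$ be such a process, with $X_0(0)=0$. On four disjoint subintervals of length $\lfloor\ell/5\rfloor$, with left ends $x_i$, run stationary free processes $X^i$. The variables
$$U_i=X^i_t(x_i)-X^i_0(x_i)-vt+\operatorname{osc}X^i_0$$
are independent, and $\mathbb E|U_i|\le C\sqrt\ell$ by Lemma 4. Hence $\min_iU_i$ is small. By comparison,
$$X_t(0)-vt\le\operatorname{osc}X_0+\operatorname{osc}X_t+\min_iU_i ,$$
so $X_t(0)-vt$ is small.

Let $g$ be the free process with $g_0(y)=y$. For every even integer $j$, Lemma 5 and (10) give
$$\mathbb P\big(\min g_t\ge j+\operatorname{osc}X_0+C\log\ell\big)\le2\,\mathbb EF(g_t,X_0-j)=2\,\mathbb EF(g_0,X_t-j)\le2\,\mathbb P(X_t(0)\ge j).$$
So $\min g_t-vt$ is small. Since $g$ starts from the empty configuration, $g_t-X_t$ is nondecreasing. Thus $g_t(0)\le\min g_t+\operatorname{osc}X_t$, which proves (11).

Choose a power of two $T'\in[T,2T)$. Consider the event that some dyadic time interval of length $2^{-j}T'\ge1$ has $\Gamma$ exceeding $v2^{-j}T'+u2^{-j/24}(T')^{1/3}$. By (11), its probability is at most
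$$C\sum_j2^j(u2^{7j/24})^{-4}\le Cu^{-4}.$$
Off this event, binary expansion and subadditivity give $\Gamma(0,t)\le vt+CuT^{1/3}$ at all integer times $t\le T'$. Monotonicity handles the other times. ∎

We apply Lemma 6 at the vertices $0$ and $N$ through their neighbours, at an additive cost of $2$.

**From now on, $T=sN^{3/2}$ with $0<s\le1/27$.**

**Lemma 7 (upper bound).** *Given $s$ and $\varepsilon>0$, there is $K$ such that, for large $N$, every bulk path satisfies*
$$\mathbb P\big(\max h_T\le\min h_0+vT+K\sqrt N\big)\ge1-\varepsilon .$$

*Proof.* Dominate $h$ by the free process on $[1,N-1]$ with the same initial data. Lemma 6 controls this process at a vertex where it is initially minimal. It therefore suffices to prove the following, where we rename the length $N$: from any initial state, at any fixed time at least $sN^{3/2}$, a free process has oscillation at most $C_{s,\varepsilon}\sqrt N$ with probability at least $1-\varepsilon/2$.

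Let $h$ now denote this free process, and fix a large constant $C_1\ge1/\theta_0$. We claim that for $1\le\kappa\le\theta_0\sqrt N$ and $t=\kappa^{-1/2}N^{3/2}$,
$$\operatorname{osc}h_0\le2C_1\kappa\sqrt N\quad\Longrightarrow\quad\mathbb P\big(\operatorname{osc}h_t>C_1\kappa\sqrt N\big)\le C\kappa^{-1/2}. \tag{12}$$

Let $X$ be a stationary $\theta$-process with $\theta=\kappa/\sqrt N$, and let $X'$ be a stationary free process. Comparing $h$ with $X'$ gives
$$
\begin{aligned}
\min(h_t-X_t)-\max(h_0-X_0)\ge{}&[X'_t(0)-X'_0(0)]-[X_t(0)-X_0(0)]-\operatorname{osc}h_0\\
&-\operatorname{osc}X_0-\operatorname{osc}X_t-\operatorname{osc}X'_0-\operatorname{osc}X'_t .
\end{aligned}
$$
By Lemma 4, the right side differs from $(v-v_\theta)t\ge c\kappa^{3/2}\sqrt N$ by at most $C\kappa\sqrt N$ in $L^1$. So it is positive with probability at least $1-C\kappa^{-1/2}$.

In that case Lemma 1 shows that the configuration of $h_t$ lies below that of $X_t$. The lemma applies because a ring at $0$ fills site $1$ in both processes, and a ring at $N$ empties site $N$ in $h$. Hence
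$$\max_{x<y}(h_t(x)-h_t(y))\le\operatorname{osc}X_t .$$
By (7), $\operatorname{osc}X_t>C_1\kappa\sqrt N$ has probability at most $Ce^{-\kappa^2}$ when $C_1$ is large. Reflection bounds the opposite differences. This proves (12).

Apply (12) successively with $\kappa=2^j\kappa_0$, decreasing $j$ from its largest admissible value to $0$. The first hypothesis holds because $\operatorname{osc}h_0\le N$. The total time is at most $C\kappa_0^{-1/2}N^{3/2}$, and the total failure probability is at most $C\kappa_0^{-1/2}$. Take $\kappa_0$ large, and start the procedure so that it ends at the required time. ∎

**Lemma 8 (lower bound).** *Let $\psi:[0,1]\to\mathbb R$ be Lipschitz and let $\varepsilon>0$. For all sufficiently small $s$ and all large $N$, the following holds. If a solution has $h_0(x)\ge\sqrt N\psi(x/N)-2$ on $[0,N]$, then with probability at least $1-\varepsilon$,*
$$h_t(x)\ge vt+\sqrt N\,(\psi(x/N)-3)\qquad(0\le t\le T,\ 0\le x\le N).$$
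*The same statement holds for the ASEP on $\mathbb Z$ when $h_0=|\cdot-y|$ for some $y\in[0,N]$.*

*Proof.* Thin the boundary up-clocks to the rates $\gamma+v$ and $\delta+v$, as (MC) allows. At this triple point the uniform measure is stationary. Let $Y$ be the stationary process. In the case of $\mathbb Z$, let $Y$ be the stationary process of density $1/2$.

At every vertex, $Y_T(x)-Y_0(x)-vT$ has mean zero. By Lemma 6, its $L^1$ norm is therefore at most $CT^{1/3}=Cs^{1/3}\sqrt N$. Both $Y_0$ and $Y_T$ have the spatial increments of a simple random walk. A union bound over a fine macroscopic grid, together with the modulus of continuity of the walk, gives
$$\lim_{s\downarrow0}\limsup_{N}\mathbb P\Big(\max_{0\le x\le N}|Y_T(x)-Y_0(x)-vT|\ge\tfrac12\sqrt N\Big)=0. \tag{13}$$

Let $\mathcal B$ be the event that $Y_t(x)\le Y_0(x)+vt-\sqrt N$ for some $t\le T$ and $x\in[0,N]$. Apply Lemma 6 from the first such time, at such a vertex. For small $s$, the event in (13) then has conditional probability at least $1/2$. Hence $\lim_{s\downarrow0}\limsup_N\mathbb P(\mathcal B)=0$.

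Normalize $Y_0(0)=\sqrt N(\psi(0)-1)$. By Donsker's theorem, the event
$$\sqrt N\big(\psi(x/N)-\tfrac32\big)\le Y_0(x)\le\sqrt N\big(\psi(x/N)-\tfrac12\big)\qquad(0\le x\le N)$$
has probability at least some $c_\psi>0$, and it is independent of $h$. On this event $Y_0\le h_0$. On $\mathbb Z$ this inequality holds everywhere, because $Y_0(y)\le0$. Thus $Y_t\le h_t$, and the asserted bound holds off $\mathcal B$. Its failure probability is therefore at most $\mathbb P(\mathcal B)/c_\psi$. ∎

## 5. Agreement on a window spreads

Let $g$ be the ASEP on $\mathbb Z$ started from $g_0(x)=|x|$. Tracy and Widom [TW] proved that $(vt-g_t(0))/t^{1/3}$ converges in law to a positive multiple of a GUE Tracy–Widom variable. That law has full support. So there is $c_0>0$ with
$$\mathbb P\big(g_t(0)\le vt-t^{1/3}\big)\ge2c_0\qquad\text{for all large }t. \tag{14}$$

**Proposition 9.** *Fix $K,s>0$ and $w\in(0,1/100)$, and put $y_j=\lfloor N/2\rfloor+j\lfloor wN\rfloor$. There is $p>0$ such that the following holds for large $N$. If $h_0$ and $h'_0$ have oscillation at most $K\sqrt N$ and agree on $[y_{-3},y_3]$, then their solutions satisfy $\mathbb P(h_{2T}=h'_{2T})\ge p$.*

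*Proof.* By decreasing $s$ and then increasing $K$, we may assume that Lemma 7, and Lemma 8 with $\psi=0$, hold with $\varepsilon=1/4$. Normalize $h_0(y_0)=0$, so that $|h_0|,|h_0'|\le K\sqrt N$.

For an interval $I$, let $h^I$ be the solution started from $\min_{y\in I}(h_0(y)+|\cdot-y|)$. Put $M=h^{[y_{-3},y_3]}$, which is the same for $h$ and $h'$. Let $O$ be the solution started from the minimum of $h_0^{[0,y_{-3}]}$, $h_0^{[y_3,N]}$ and their two analogues for $h'$. Put $B=2K+7$ and
$$\sigma=\inf\{t:\ \min M_t\le vt-B\sqrt N\}.$$
We will show that with positive probability $\sigma$ occurs early, while $O$ is still much higher than $\min M$.

**Step 1: an event for the outer clocks.** Define $\psi$ as a function of $\rho=|u-\frac12|/w$ by
$$\psi(u)=\begin{cases}-2B,&\rho\le1.2,\\ 2B,&1.8\le\rho\le2.2,\\ -K,&\rho\ge2.5,\end{cases}$$
with linear interpolation in between. Let $k_0(x)$ be the largest integer of the parity of $x$ that is at most $\sqrt N\psi(x/N)$. For large $N$ this is a height function. Let $k$ be its solution when the clocks strictly between $y_{-1}$ and $y_1$ are replaced by independent copies.

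Apply Lemma 8 to $k$. Apply Lemma 6 at $y_{\pm1}$ and $y_{\pm2}$, with intervals pointing away from the centre. For $\tau=s'N^{3/2}$, with $s'\le s$ small enough, we obtain an event $\mathcal E_{\rm out}$ of probability at least $1/2$. It does not involve the true clocks strictly between $y_{-1}$ and $y_1$. On this event, for all $t\le\tau$,
$$k_t(x)\ge vt+\sqrt N(\psi(x/N)-3)\quad(0\le x\le N), \tag{15}$$
$$k_t(y_{\pm1})\le vt-(2B-1)\sqrt N,\qquad M_t(y_j)\le vt+(K+1)\sqrt N\quad(j=\pm1,\pm2). \tag{16}$$

**Step 2: $O$ stays high.** On $\mathcal E_{\rm out}$, we claim that for $t\le\min(\sigma,\tau)$,
$$O_t\ge k_t\ \text{ on }[0,y_{-1}]\cup[y_1,N],\qquad O_t\ge M_t+B\sqrt N\ \text{ on }[y_{-2},y_2]. \tag{17}$$
Both inequalities hold initially for large $N$, because
$$O_0(x)\ge-K\sqrt N+\operatorname{dist}\big(x,[0,y_{-3}]\cup[y_3,N]\big).$$

We argue by induction on the rings. By monotonicity, the first inequality can first fail only at $y_{\pm1}$, and the second only at $y_{\pm2}$.

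After a ring at $y_{\pm1}$, the second inequality still holds. Since $M_t\ge vt-B\sqrt N-2$ for $t\le\sigma$, it gives $O_t\ge vt-2\ge k_t$ at that vertex, by (16).

After a ring at $y_{\pm2}$, the first inequality still holds. By (15) and (16), it gives $O_t\ge vt+(2B-3)\sqrt N\ge M_t+B\sqrt N$ at that vertex.

This proves (17). If also $\sigma\le\tau$, then (15) and (17) give
$$\min O_\sigma\ge v\sigma-(K+3)\sqrt N. \tag{18}$$

**Step 3: an event for the inner clocks.** Divide $[0,\tau]$ into $n$ periods of length $t_0=\tau/n$. In each period run an ASEP $g$ on $\mathbb Z$, started afresh from $|\cdot-y_0|$. It uses the true clocks strictly between $y_{-1}$ and $y_1$, and new independent clocks elsewhere. Call the period good if
$$g_{t_0}(y_0)\le vt_0-t_0^{1/3}\qquad\text{and}\qquad g_t(y_{\pm1})\ge vt+2B\sqrt N\quad(0\le t\le t_0).$$

Choose $n$, independently of $N$, so large that $nt_0^{1/3}>(B+K)\sqrt N$ and the second condition has probability at least $1-c_0$. The latter is possible by Lemma 8, applied to a large multiple of $|u-\frac12|$. By (14), the event $\mathcal E_{\rm in}$ that all periods are good has probability at least $c_0^{\,n}$. It is independent of $\mathcal E_{\rm out}$.

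Suppose both events occur and $\sigma>\tau$. Consider a period starting at time $t_1$. Then $M_{t_1}(y_0)\ge vt_1-B\sqrt N$. So by (16), the inequality
$$M_{t_1+t}\le M_{t_1}(y_0)+g_t$$
holds at $y_{\pm1}$ throughout the period. It also holds everywhere at $t=0$. By monotonicity it holds on all of $[y_{-1},y_1]$.

Summing over the periods,
$$M_\tau(y_0)\le v\tau-nt_0^{1/3}<v\tau-B\sqrt N,$$
which contradicts $\sigma>\tau$. Hence, with probability at least $c_0^{\,n}/2$, we have $\sigma\le\tau$ and (18).

**Step 4: coalescence.** From time $\sigma$, apply Lemma 7 to $M$, and Lemma 8 with $\psi=0$ to a shift of $O$. With conditional probability at least $1/2$,
$$\min O_{\sigma+T}-\max M_{\sigma+T}\ge(B-2K-6)\sqrt N=\sqrt N .$$
The inequality $O\ge M+\sqrt N$ then persists until time $2T$. All four outer solutions lie above $O$.

Now apply Lemma 2 at time $2T$, with $j=\lfloor\sqrt N/2\rfloor$, to two pairs. The pair $(M,h^{[y_3,N]})$ gives $h_{2T}^{[y_{-3},N]}=M_{2T}$. The pair $(h^{[0,y_{-3}]},h^{[y_{-3},N]})$ then gives $h_{2T}=M_{2T}$.

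In each pair the initial difference is even and nondecreasing, as the lemma requires. Indeed, the second function has slope $-1$ to the left of the common endpoint of the two intervals, and the first has slope $+1$ to its right.

The same argument applies to $h'$. Therefore
$$\mathbb P(h_{2T}=h'_{2T})\ge c_0^{\,n}/4-4\epsilon_j\ge c_0^{\,n}/8$$
for large $N$. ∎

## 6. Proof of the theorem

**Part (a).** It suffices to prove that, for every small $s$, the solutions started from the empty and full configurations coalesce by time $6T$ with probability bounded below. Let $h$ be either solution, with configuration $\eta$.

Take $\varepsilon=1/30$. Choose $s$ small and then $K\ge3$, so that Lemma 7, and Lemma 8 with $\psi=0$, apply for both durations $T$ and $4T$. Outside an event of probability $3\varepsilon$,
$$\min h_{4T}-\max h_T\ge3vT-2K\sqrt N,\qquad\operatorname{osc}h_{4T}\le2K\sqrt N. \tag{19}$$

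At time $T$, start a light process $\zeta$ from the stationary law of Lemma 3 with $r\ge3K\sqrt N$. Put $\zeta^+=1\{\zeta\ne0\}$ and $\zeta^-=1\{\zeta=1\}$. Let $H^\pm$ be their height functions, with $H^+(0)=H^-(0)$ equal to twice the net number of entries at the left end.

Both $H^+$ and $H^-$ are bulk paths, and $H^+(N)=H^-(N)-2r$. So at all times
$$\min H^-\le\max H^+,\qquad\min H^+\le\max H^--2r .$$

Apply Lemma 7 to both paths on each of the three periods of length $T$ between times $T$ and $4T$. Use the last display to switch paths at times $2T$ and $3T$. Outside an event of probability $6\varepsilon$,
$$\max H^\pm_{4T}-\min H^\pm_T\le3vT+3K\sqrt N-2r\le3vT-3K\sqrt N .$$
Together with (19), this gives
$$\min(h_{4T}-H^\pm_{4T})>\max(h_T-H^\pm_T).$$

After any boundary ring, $\zeta^-\le\eta\le\zeta^+$ holds at the adjacent site. Lemma 1 therefore gives $\zeta^-_{4T}\le\eta_{4T}\le\zeta^+_{4T}$ everywhere.

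By Lemma 3, outside one more event of probability $\varepsilon$, the central window has no light particle at time $4T$. The empty and full solutions then have the same configuration on that window. The total exceptional probability is at most $13\varepsilon<1/2$. Shift one height function so that they agree on the window, and apply Proposition 9 with $2K$ in place of $K$. This proves (a).

**Part (b).** Fix $\varepsilon>0$. Applying Lemmas 7 and 8 to a stationary solution gives $K$ such that, in stationarity, $\operatorname{osc}h\le K\sqrt N$ with probability at least $1-\varepsilon$.

Now start from the empty configuration $h_0(x)=x$. Apply Lemma 6 at vertex $0$, and Lemma 8 with $\psi(u)=(K+5)u$. For all small $s$ and large $N$, with probability at least $1-\varepsilon$,
$$h_T(0)\le vT+\sqrt N,\qquad h_T(N)\ge vT+(K+2)\sqrt N .$$
Then $\operatorname{osc}h_T>K\sqrt N$. The oscillation is a function of the configuration, so $d_N(T)\ge1-2\varepsilon$.

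**Consequences.** Iterating (a) with $s=1$ bounds the probability of no coalescence by time $t$ by $(1-p)^{\lfloor t/N^{3/2}\rfloor}$. This bounds $d_N(t)$, and with (b) it gives $t_{\rm mix}(\varepsilon)\asymp N^{3/2}$.

An eigenfunction with nonzero eigenvalue $\Lambda$ is nonconstant. Evaluating the semigroup at two states where it differs shows that $|e^{\Lambda t}|$ is at most a constant times the same bound. Hence $\operatorname{Re}\Lambda\le-cN^{-3/2}$.

Finally, by (b) there is $s_1>0$ with $t_{\rm mix}(1/2)\ge s_1N^{3/2}$ for large $N$. By (a) with $s=s_1/2$, there is $p>0$ with $t_{\rm mix}(1-p/2)\le s_1N^{3/2}/2$. The ratio of these two mixing times is at least $2$ for all large $N$, so there is no cutoff. ∎
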